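# Partial regularity of $W^{s,p}$-harmonic and $p$-harmonic maps into arbitrary closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the fractional $p$-Laplace system are Hölder continuous for all $s$ and $p$, as conjectured by Vincent. We deduce partial regularity of minimizing $W^{s,p}$-harmonic maps into every closed manifold. We obtain a monotonicity formula for $1<p\le2$, and show that none exists for stationary maps when $p>2$ and $sp<1$. Finally, we show that a monotonicity formula with non-integer exponent forces $\varepsilon$-regularity. This gives partial regularity of stationary maps into arbitrary closed manifolds, both for fractional energies and for the classical $p$-energy with $p\notin\mathbb N$.

## 1. Introduction

### 1.1. Setting

Let $0<s<1<p<\infty$ and let $\Omega\subset\mathbb R^n$ be open. Let $\mathcal N\subset\mathbb R^N$ be a smooth compact submanifold without boundary, with nearest point projection $\pi$. Write $(f)_A$ for the mean of $f$ on $A$, and put
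$$\alpha=sp,\qquad d=n-\alpha,\qquad d\nu=\frac{dx\,dy}{|x-y|^{n+\alpha}},\qquad \delta f=f(x)-f(y),\qquad J(a)=|a|^{p-2}a .$$
We use the quantities
$$[u]_A^p=\iint_{A\times A}|\delta u|^pd\nu,\qquad E(u;A)=\iint_{\mathbb R^{2n}\setminus(A^c\times A^c)}|\delta u|^pd\nu,\qquad \langle u,\varphi\rangle=\iint J(\delta u)\cdot\delta\varphi\,d\nu,$$
$$D_u(x)=\int_{\mathbb R^n}\frac{|\delta u|^p\,dy}{|x-y|^{n+\alpha}},\qquad \mu_u=D_u\,dx,\qquad \theta_u(x,r)=r^{-d}\mu_u(B_r(x)).$$

Let $u:\mathbb R^n\to\mathcal N$ have $\mu_u$ locally finite in $\Omega$.

- It is *minimizing* if $E(u;K)\le E(w;K)$ whenever $K\subset\Omega$ is compact and $w:\mathbb R^n\to\mathcal N$ equals $u$ off $K$.
- It is *stationary* if it is critical for all variations $\pi(u+\tau\varphi)$ and $u\circ(\mathrm{id}+\tau X)$, with $\varphi,X$ smooth and compactly supported in $\Omega$.

Minimizing maps are stationary. *Stationary $p$-harmonic maps* are defined in the same way for the energy $\int|\nabla u|^p$.

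### 1.2. Previous results

**Systems.** Scalar fractional $p$-harmonic functions are Hölder continuous [DKP]. For systems, Behn, Diening, Nowak and Scharle [BDNS] proved local boundedness and asked about Hölder continuity. This is Conjecture 1.5 of Vincent [V]. For $p\ne2$ and $sp\le n$, it was known when $sp$ is equal or close to $n$ [V, KNS].

**Fractional harmonic maps.** For $p=2$, partial regularity is known for $s=1/2$ through the theory of free boundary harmonic maps (see [MS]), for sphere targets [MPS], and for minimizers with $n=1$ [MSY]. Minimizers with $sp=n$ are treated in [MaS].

For $p\neq2$ and $sp<n$, Vincent [V] proved that minimizers are Hölder continuous off a set of dimension less than $n-sp$. That result requires $sp$ close to $n$, and $\pi_0(\mathcal N)=\dots=\pi_{\lambda-2}(\mathcal N)=0$ for an integer $\lambda>\max\{p,2\}$. The existence of a monotonicity formula for $p\ne2$ is posed there as an open problem.

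**Classical $p$-harmonic maps.** Minimizers are regular off a set of dimension at most $n-\lfloor p\rfloor-1$ [HL, Lu]. For stationary maps, partial regularity is known for $p=2$ [Ev, Be], and for general $p$ when the target is a sphere or a homogeneous space (see [TW, NVV]). To my knowledge, the case of a general target was open for every $p\in(1,n)$ other than $2$.

### 1.3. New results

For a ball $B_R=B_R(x_0)$ put
$$H(u;B_R)=(|u|^p)_{B_R}^{1/p}+\Big(R^\alpha\int_{B_R^c}\frac{|u(y)|^{p-1}}{|y-x_0|^{n+\alpha}}\,dy\Big)^{1/(p-1)} .$$

**Theorem A.** Let $\mathsf k(x,y)$ be measurable and symmetric, with $\Lambda^{-1}\le\mathsf k\le\Lambda$. Let $u:\mathbb R^n\to\mathbb R^N$ belong to $W^{s,p}_{\rm loc}(\Omega)$, with $\int|u|^{p-1}(1+|y|)^{-n-\alpha}dy<\infty$. Suppose that
$$\iint J(\delta u)\cdot\delta\varphi\;\mathsf k\,d\nu=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega;\mathbb R^N).$$
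There are $\gamma,C>0$, depending only on $n,s,p,\Lambda$, such that
$$[u]_{C^{0,\gamma}(B_{R/4})}\le CR^{-\gamma}H(u;B_R)\qquad\text{whenever } B_R\Subset\Omega .$$

**Theorem B.** Let $sp<n$ and let $u$ be minimizing, with $\mathcal N$ arbitrary. Then $u$ is locally Hölder continuous off a relatively closed set $\Sigma\subset\Omega$ with $\mathcal H^{n-sp}(\Sigma)=0$. If also $\limsup_{r\to0}\theta_u(x,r)\le\Lambda$ for all $x\in\Omega$, then $\dim_{\mathcal H}\Sigma\le n-sp-\zeta$, where $\zeta=\zeta(n,s,p,\mathcal N,\Lambda)>0$.

For the maps and targets considered in [V], the additional hypothesis holds for all $sp<n$ by the Caccioppoli inequality [V, Theorem 3.2].

**Theorem C.** Let $1<p\le2$ and $sp<n$, with $\mathcal N$ arbitrary.

1. Stationary maps satisfy the monotonicity formula (4.2) below.
2. Suppose that $u$ is minimizing, or that $u$ is stationary and $sp\ne1$. Then $u$ is locally Hölder continuous off a relatively closed set $\Sigma$ with $\dim_{\mathcal H}\Sigma\le n-\lfloor sp\rfloor-1$.

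**Theorem D.** Let $p>2$, $sp<1$ and $n\ge1$. There are $\omega>0$ and an ellipsoid $\mathcal N\subset\mathbb C\times\mathbb R$ such that
$$u(x)=\operatorname{sgn}(x_1)\,(|x_1|^{i\omega},1)$$
is a stationary map $\mathbb R^n\to\mathcal N$.

This map satisfies $u(e^{2\pi/\omega}x)=u(x)$ but is not $0$-homogeneous. In this range, therefore, no scale-invariant quantity can be monotone in the radius for all stationary maps and constant only for homogeneous ones.

**Theorem E.** Let $p\in(1,n)$ be a non-integer, and let $u\in W^{1,p}(\Omega;\mathcal N)$ be a stationary $p$-harmonic map, with $\mathcal N$ arbitrary. Then $u$ is locally Hölder continuous off a relatively closed set $\Sigma$ whose compact subsets have upper Minkowski dimension at most $n-\lfloor p\rfloor-1$.

The bound in Theorem E is attained by $x\mapsto x'/|x'|$, where $x'$ consists of the first $\lfloor p\rfloor+1$ coordinates.

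We do not treat stationary maps at the integer exponents excluded in Theorems C and E. Nor do we decide whether the dimension bound in Theorem C holds for minimizers when $p>2$.

### 1.4. Elementary facts

Jensen's inequality gives, for $B=B_r(x)$,
$$(|u-(u)_B|^p)_B\le Cr^{-d}[u]_B^p,\qquad r^\alpha\int_{\mathbb R^n}\frac{|u(y)-(u)_B|^p}{(r+|y-x|)^{n+\alpha}}\,dy\le C\theta_u(x,r).\tag{1.1}$$
The same estimates hold for cubes.

If $A\subset B_1$ has positive measure and $x\in B_1$, then
$$\int_{B_2\setminus A}|x-y|^{-n-\alpha}dy\ge c|A|^{-\alpha/n}.\tag{1.2}$$
To see this, integrate over the ball about $x$ of volume $2|A|$ if $2|A|\le|B_1|$, and over $B_2\setminus B_1$ otherwise.

Let $\Pi^\perp(a)$ be the projection onto the normal space at $a\in\mathcal N$. A stationary map satisfies $\langle u,\varphi\rangle=\langle u,\Pi^\perp(u)\varphi\rangle$. Since $|\Pi^\perp(a)(a-b)|\le C|a-b|^2$ for $a,b\in\mathcal N$,
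$$|\langle u,\varphi\rangle|\le C\int|\varphi|\,d\mu_u.\tag{1.3}$$
By mollification, (1.3) holds for all bounded $\varphi\in W^{s,p}$ with compact support in $\Omega$. Likewise, the equation in Theorem A holds for all $\varphi\in W^{s,p}$ with compact support in $\Omega$.

## 2. Proof of Theorem A

We trap the image of $u$ in successively smaller balls, a strategy going back to Caffarelli [Ca]. For scalar $\psi$ we have the identity
$$2J(\delta u)\cdot\delta(\psi u)=|\delta u|^p\big(\psi(x)+\psi(y)\big)+|\delta u|^{p-2}\,\delta(|u|^2)\,\delta\psi .\tag{2.1}$$
The first lemma is due to [BDNS] when $\mathsf k=1$. We include the proof to cover coefficients.

**Lemma 2.1.** If $B_R\Subset\Omega$, then $\sup_{B_{R/2}}|u|\le CH(u;B_R)$.

*Proof.* Normalize so that $B_R=B_1$ and $H(u;B_1)\le1$. For $M\ge1$ put
$$r_j=\tfrac12(1+2^{-j}),\quad \lambda_j=M(2-2^{-j}),\quad w_j=(|u|-\lambda_j)_+,\quad Y_j=M^{-p}\int_{B_{r_j}}w_j^p .$$
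Let $\phi=\big(1-\frac{\lambda_j+\lambda_{j+1}}{2|u|}\big)_+$, and let $\eta$ be a cutoff between $B_{r_{j+1}}$ and $B_{(r_j+r_{j+1})/2}$. Test the equation with $\eta^p\phi u$.

Let $x,y\in B_{r_j}$, with $\eta(x)\ge\eta(y)$ by symmetry. Since $\delta(|u|^2)\delta\phi\ge0$, (2.1) and Young's inequality give
$$J(\delta u)\cdot\delta(\eta^p\phi u)\ge\tfrac14\eta(x)^p(\phi(x)+\phi(y))|\delta u|^p-C\phi(y)|u(y)|^p|\delta\eta|^p .$$
For the remaining pairs use $J(a-b)\cdot a\ge-C|a||b|^{p-1}$. They contribute at least $-C^{j+1}\int_{B_{r_j}}\phi|u|$.

On $\{\phi>0\}$ we have $1\le|u|\le2^{j+3}w_j$, and on $\{w_{j+1}>0\}$ we have $\phi\ge2^{-j-3}$. Hence $[\eta w_{j+1}]^p_{\mathbb R^n}\le C^{j+1}M^pY_j$. Also $|\{\eta w_{j+1}>0\}|\le2^{(j+1)p}Y_j$.

By (1.2), $Y_{j+1}\le C^{j+1}Y_j^{1+\alpha/n}$. Since $Y_0\le CM^{-p}$, we get $Y_j\to0$ for a large constant $M$. ∎

The next lemma is the main step. It uses the first term in (2.1) as a source of strict subharmonicity for $|u|^2$.

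**Lemma 2.2.** For every $\varepsilon>0$ there is $\tau\in(0,1)$ with the following property. Suppose that $B_2\Subset\Omega$, that $|u|\le1$ in $B_2$, and that
$$\int_{B_2^c}\frac{(|u|-1)_+^{p-1}}{|y|^{n+\alpha}}\,dy\le\tau^{p-1},\qquad \int_{B_2}|u-b|^p\ge\varepsilon\quad\text{for all }|b|\le1 .$$
Then $|u|^2\le1-\tau/2$ in $B_{1/2}$.

*Proof.* Fix $\eta\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{1/2}$. Put $f=|u|^2$ and $m=\max\{1,p/2\}<p$. For $h\ge0$ let
$$w=(f-1+\tau\eta-h)_+\mathbf 1_{B_2},\qquad A_h=\{w>0\}\subset B_1 .$$
Test the equation with $\psi u$, where $\psi=w^m$.

*Pairs in $B_2\times B_2$.* Suppose the last term of (2.1) is negative. Then $x$ or $y$ lies in $A_h$, and $\delta f$ and $\delta f+\tau\delta\eta$ have opposite signs. Therefore $|\delta f|,|\delta w|\le\tau|\delta\eta|$.

If $p\ge2$, put $\bar w=\max\{w(x),w(y)\}$. Then
$$|\delta u|^{p-2}|\delta f||\delta\psi|\le m\,(|\delta u|^p\bar w^m)^{\frac{p-2}p}\tau^2|\delta\eta|^2\le\tfrac12|\delta u|^p\bar w^m+C\tau^p|\delta\eta|^p .$$
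If $p<2$, the inequality $|\delta f|\le2|\delta u|$ bounds the same term by $2|\delta f|^{p-1}|\delta w|\le2\tau^p|\delta\eta|^p$.

*Pairs with $x\in A_h$ and $y\notin B_2$.* Put $a=u(x)$, $b=u(y)$ and $t=\tau+(|b|-1)_+$. Note that $1-\tau\le|a|\le1$. If $|b|\le|a|$, then $J(a-b)\cdot a\ge0$. Otherwise
$$(a-b)\cdot a\ge-(|b|-|a|)\ge-t,\qquad |b|-|a|\le|a-b|\le2+t .$$
In both cases $J(a-b)\cdot a\ge-C(t^{p-1}+t^{e})$, where $e=\min\{1,p-1\}$.

Adding the contributions, and using the tail hypothesis with Hölder's inequality, we obtain
$$I:=\iint_{B_2\times B_2}w(x)^m|\delta u|^pd\nu\le C\tau^p|A_h|+C\tau^{e}\int w^m .$$
The last hypothesis, applied with $b=u(x)$, gives $I\ge c\varepsilon\int w^m$. So for $\tau$ small in terms of $\varepsilon$,
$$I\le C\tau^p|A_h|,\qquad \int w^m\le C_\varepsilon\tau^p|A_h| .$$

For $x\in A_h$ and $y\in B_2\setminus A_h$ we have $w(x)\le2|\delta u|+\tau|\delta\eta|$. Since $w\le1$, (1.2) and the bound on $I$ give
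$$\int w^{m+p}\le C\tau^p|A_h|^{1+\alpha/n}.$$
Fix $\vartheta\in(0,1)$ with $q:=m+\vartheta p<p$. By Hölder's inequality, for $h'>h$,
$$(h'-h)^q|A_{h'}|\le\int w^q\le C_\varepsilon\tau^p|A_h|^{1+\vartheta\alpha/n}.$$
The De Giorgi–Stampacchia iteration yields $|A_h|=0$ for $h=C_\varepsilon\tau^{p/q}$. Since $p/q>1$, this level is at most $\tau/2$ when $\tau$ is small. ∎

*Proof of Theorem A.* Call $u$ *$(b,M,r)$-controlled* at the origin if $B_{2r}\Subset\Omega$ and
$$|u-b|\le M\ \text{ in }B_{2r},\qquad r^\alpha\int_{B_{2r}^c}\frac{(|u-b|-M)_+^{p-1}}{|y|^{n+\alpha}}\,dy\le(\tau M)^{p-1}.$$
We find constants $\tau,\kappa,\sigma\in(0,1)$ such that this implies $(b',\kappa M,\sigma r)$-control for some $b'$. By scaling and translating we may take $(b,M,r)=(0,1,1)$.

Suppose first that $\int_{B_2}|u-b'|^p<\varepsilon$ for some $|b'|\le1$. Lemma 2.1, applied to $u-b'$ on $B_{2\rho}$, gives
$$\sup_{B_\rho}|u-b'|\le C_\rho\varepsilon^{1/p}+C\rho^{\alpha/(p-1)},$$
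with constants independent of $\tau\le1$. Fix $\rho\le1/2$ and then $\varepsilon$ so that the right side is at most $1/2$.

Now take $\tau$ from Lemma 2.2 and put $\kappa=(1-\tau/2)^{1/2}$. If no such $b'$ exists, Lemma 2.2 applies, and we set $b'=0$.

In both cases $|u-b'|\le\kappa$ in $B_\rho$, and $\int_{B_\rho^c}|u-b'|^{p-1}|y|^{-n-\alpha}dy\le C_\rho$. Any $\sigma\le\rho/2$ with $C_\rho\sigma^\alpha\le(\tau\kappa)^{p-1}$ then gives the required control.

By Lemma 2.1, $u$ is $(0,CH(u;B_R),R/8)$-controlled at every point of $B_{R/4}$. Iteration proves the theorem with $\gamma=\log\kappa/\log\sigma$. ∎

## 3. Monotonicity with a non-integer exponent

In this section $d\in(0,n)$ is arbitrary. We identify $\mathbb R^n$ with $\mathbb R^n\times\{0\}$ and write $\mathbf B_r(x)$ for open balls in $\mathbb R^{n+1}$.

Marstrand's theorem on integer densities was used in [NVV, MPS] to obtain compactness once $\varepsilon$-regularity was known. We use a related quantitative statement to prove $\varepsilon$-regularity itself. Its proof combines Gaussian moments, as in Preiss [Pr], with the counting argument of Cheeger and Naber [CN]. We compare densities by their ratios rather than their differences, so that no lower density bound is needed.

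**Proposition 3.1.** Let $\kappa>\lfloor d\rfloor$. There are $\lambda,C>0$, depending only on $n,d,\kappa$, with the following property. Let $\mathbf m$ be a Radon measure on $\mathbb R^{n+1}$ and let $M>0$. Suppose that for each $x\in B_2\subset\mathbb R^n$ the function
$$\Theta(x,r)=r^{-d}\,\mathbf m(\mathbf B_r(x))$$
is nondecreasing on $(0,1]$, with $\Theta(x,1)\le M$. Then for $0<r\le1$ the set
$$Z_r=\{x\in B_1:\Theta(x,r)\ge r^\lambda M\}$$
can be covered by at most $Cr^{-\kappa}$ balls of radius $r$.

*Proof.* Put $k=\lfloor d\rfloor$.

**Step 1: flatness.** We claim that for each $\rho\in(0,1)$ the following holds for all sufficiently large $L$. Suppose that $Lr\le1$, that $Y\subset B_1$ has diameter at most $2r$, and that
$$0<\Theta(x,Lr)\le(1+1/L)\,\Theta(x,r/L)\qquad\text{for all }x\in Y.\tag{3.1}$$
Then $Y$ lies within distance $\rho r$ of an affine $k$-plane.

Suppose this fails along a sequence $L\to\infty$. For each counterexample choose $x_0,\dots,x_{k+1}\in Y$, each at distance at least $\rho r$ from the affine hull of its predecessors. Translate $x_0$ to $0$, dilate $r$ to $1$, and multiply the measure by a constant so that $\Theta(0,1)=1$. Monotonicity now holds for centres in $B_L$ and radii up to $L$.

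Along a subsequence the measures converge weakly, and the points converge to $0,x_1,\dots,x_{k+1}$, with $x_1,\dots,x_{k+1}$ linearly independent. Denote the limit measure again by $\mathbf m$.

By (3.1), $\mathbf m(\mathbf B_r(0))=r^d$ for all $r$. Thus for every $x\in\mathbb R^n$ the nondecreasing function $\Theta(x,\cdot)$ tends to $1$ at infinity. By (3.1) again, it is constant when $x=x_l$. Hence
$$\mathbf m(\mathbf B_r(x))\le r^d\quad(x\in\mathbb R^n,\ r>0),\qquad\text{with equality for }x=0,x_1,\dots,x_{k+1}.$$

Let $\mathbb E_\tau$ denote expectation for the probability measure proportional to $e^{-\tau|X|^2}d\mathbf m(X)$. By the layer cake formula,
$$F_\tau(x):=\frac{\int e^{-\tau|X-x|^2}d\mathbf m}{\int e^{-\tau|X|^2}d\mathbf m}=e^{-\tau|x|^2}\,\mathbb E_\tau e^{2\tau x\cdot X}\le1\qquad(x\in\mathbb R^n),$$
with equality at $0,x_1,\dots,x_{k+1}$. Since $0$ is a maximum point, $\mathbb E_\tau(x\cdot X)=0$ for all $x\in\mathbb R^n$.

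The law of $\sqrt\tau|X|$ is proportional to $r^{d-1}e^{-r^2}dr$, independently of $\tau$. In particular $2\tau\mathbb E_\tau|X|^2=d$. For fixed $x$ and $\tau\to0$, Taylor expansion gives
$$F_\tau(x)=1+\tau\big(Q_\tau(x)-|x|^2\big)+O(\tau^{3/2}),\qquad Q_\tau(x)=2\tau\,\mathbb E_\tau(x\cdot X)^2 .$$

The quadratic forms $Q_\tau$ on $\mathbb R^n$ are nonnegative and have trace at most $d$. A subsequential limit $Q$ satisfies $Q(x)\le|x|^2$, with equality at each $x_l$. The null vectors of the nonnegative form $|x|^2-Q(x)$ form a subspace, so equality holds on the span of the $x_l$. Therefore $d\ge\operatorname{tr}Q\ge k+1$, a contradiction.

**Step 2: counting.** Take $\rho$ small, and take $L=\rho^{-l}$ as in Step 1, with $l\in\mathbb N$. Choose the integer $q$ with $\rho^{q+1}<r\le\rho^q$. Call $j\in\{0,\dots,q-1\}$ *good* for $x\in Z_r$ if $l\le j\le q-l$ and
$$\Theta(x,\rho^{j-l})\le(1+1/L)\,\Theta(x,\rho^{j+l}),$$
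and *bad* otherwise. Monotonicity and telescoping give
$$\sum_{j=l}^{q-l}\log\frac{\Theta(x,\rho^{j-l})}{\Theta(x,\rho^{j+l})}\le2l\log\frac{M}{\Theta(x,r)}\le2l\lambda(q+1)\log\frac1\rho .$$
So for $\lambda\le1$, each $x\in Z_r$ has at most $C_1(1+\lambda q)$ bad indices, where $C_1=C_1(\rho,l)$.

Divide $Z_r$ into at most $2^q$ classes according to the set of bad indices. The part of one class lying in a ball of radius $\rho^j$ can always be covered by $C_0\rho^{-n}$ balls of radius $\rho^{j+1}$. If $j$ is good, Step 1 shows that $C_0\rho^{-k}$ balls suffice. Here $C_0=C_0(n)$. Thus $Z_r$ is covered by at most
$$(2C_0)^q\,\rho^{-kq}\,\rho^{-nC_1(1+\lambda q)}$$
balls of radius $\rho^q$. To finish, choose $\rho$ with $2C_0\le\rho^{-(\kappa-k)/2}$, and then $\lambda$ with $nC_1\lambda\le(\kappa-k)/2$. ∎

The next estimate takes the place of the Hardy space–BMO duality used in [Ev, Be, TW, MPS].

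**Corollary 3.2.** Let $d\notin\mathbb N$, and let $\mathbf m,M$ be as in Proposition 3.1. Let $\mu$ be an absolutely continuous measure on $\mathbb R^n$ and $u$ a locally integrable map. Suppose that, for $x\in B_2$ and $r\le1$,
$$\mu(B_r(x))\le C_0Mr^d,\qquad \big(|u-(u)_{B_{r/2}(x)}|\big)_{B_{r/2}(x)}\le C_0\,\Theta(x,r)^{1/p}.$$
Then, with $C=C(n,d,p,C_0)$,
$$\int_{B_1}|u(x)-(u)_{B_{1/2}(x)}|\,d\mu(x)\le CM^{1+1/p}.$$

*Proof.* Choose $\lfloor d\rfloor<\kappa<d$. Proposition 3.1 gives $\mu(Z_r)\le CMr^{d-\kappa}$. Splitting $B_1$ into $Z_r$ and its complement, we get
$$\int_{B_1}\Theta(x,r)^{1/p}d\mu(x)\le CM^{1+1/p}\big(r^{d-\kappa}+r^{\lambda/p}\big).$$
At every Lebesgue point of $u$, and hence $\mu$-almost everywhere,
$$|u(x)-(u)_{B_{1/2}(x)}|\le C\sum_{j\ge0}\Theta(x,2^{-j})^{1/p}.$$
Integrate this and sum the geometric series. ∎

### Proof of Theorem E

Here $d=n-p$ and $\mathbf m=\mu=|\nabla u|^pdx$. Stationary $p$-harmonic maps have two standard properties. Inner variations show that $\Theta(x,r)$ is nondecreasing in $r$. Outer variations give
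$$\Big|\int J(\nabla u)\cdot\nabla\varphi\Big|\le C\int|\varphi||\nabla u|^p\qquad\text{for }\varphi\in W_0^{1,p}\cap L^\infty.\tag{3.2}$$
We also use the Lipschitz estimate for the $p$-Laplace system [Uh, AF]: if $\operatorname{div}J(\nabla v)=0$ in $B_1$, then $\sup_{B_{1/2}}|\nabla v|^p\le C_2\int_{B_1}|\nabla v|^p$.

Fix $\rho\le1/2$ with $C_2|B_1|\rho^p<4^{-d}/2$. We claim that if $u$ is stationary in $B_4$ and $\mu(B_4)$ is small enough, then
$$\Theta(0,\rho)\le\tfrac12\Theta(0,4).\tag{3.3}$$

Otherwise there are counterexamples $u_i$ with $\varepsilon_i^p=\int_{B_4}|\nabla u_i|^p\to0$. Put $v_i=(u_i-(u_i)_{B_4})/\varepsilon_i$. A subsequence converges to some $v$, weakly in $W^{1,p}(B_4)$ and strongly in $L^p$.

Poincaré's inequality and Corollary 3.2, with $M=\varepsilon_i^p$, give
$$\int_{B_1}|v_i||\nabla v_i|^p\le C .$$
Let $0\le\eta\in C_c^\infty(B_1)$ and let $\phi$ be smooth. By (3.2),
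$$\Big|\int J(\nabla v_i)\cdot\nabla\big(\eta(v_i-\phi)\big)\Big|\le C\varepsilon_i\int\eta|v_i-\phi||\nabla v_i|^p\longrightarrow0 .$$
We may take $\phi$ arbitrarily close to $v$ in $W^{1,p}(B_1)$. It follows that $\int\eta\,J(\nabla v_i)\cdot\nabla(v_i-v)\to0$. By convexity, $\limsup\int\eta|\nabla v_i|^p\le\int\eta|\nabla v|^p$. Hence $v_i\to v$ strongly in $W^{1,p}_{\rm loc}(B_1)$.

By (3.2), $v$ solves the $p$-Laplace system in $B_1$. Therefore
$$\lim_i\rho^{-d}\int_{B_\rho}|\nabla v_i|^p\le C_2|B_1|\rho^p<4^{-d}/2 .$$
This contradicts the failure of (3.3) and proves the claim.

Iterate (3.3) at all nearby centres and apply Morrey's lemma. This gives $\varepsilon_*>0$ such that $u$ is Hölder continuous near any point $x$ with $\Theta(x,r)<\varepsilon_*$ for some $B_r(x)\Subset\Omega$.

The remaining points form a relatively closed set $\Sigma$. Rescale a small ball so that $B_4\Subset\Omega$, and take $M=1+\mu(B_4)$. For any $\kappa>\lfloor d\rfloor$ we have $\Sigma\cap B_1\subset Z_r$ for all small $r$. By Proposition 3.1, $\Sigma\cap B_1$ has upper Minkowski dimension at most $\lfloor n-p\rfloor=n-\lfloor p\rfloor-1$. ∎

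## 4. The monotonicity formula for $p\le2$

From now on $d=n-\alpha>0$. In this section $1<p\le2$, so $\alpha<2$.

By Schoenberg's theorem [Sc], there are a separable real Hilbert space $\mathsf H$ and a map $\Psi:\mathbb R^N\to\mathsf H$ such that
$$\|\Psi(a)-\Psi(b)\|^2=|a-b|^p .$$
For $p=2$ take the identity. For $p<2$ take $\Psi(a)(\xi)=c\,(e^{ia\cdot\xi}-1)|\xi|^{-(N+p)/2}$ in $L^2(\mathbb R^N;\mathbb C)$.

Thus the $W^{s,p}$ energy of $u$ is the quadratic $H^{\alpha/2}$ energy of $\Psi\circ u$. This identification commutes with inner variations.

For a bounded function $f$ on $\mathbb R^n$, its Caffarelli–Silvestre extension [CS] is
$$F(x,t)=c_{n,\alpha}\int\frac{t^\alpha f(y)\,dy}{(|x-y|^2+t^2)^{(n+\alpha)/2}},\qquad t>0,$$
where the kernel has integral $1$. Write $\mathbf B_r^+=\mathbf B_r\cap\{t>0\}$. We use three standard linear facts, valid when $f$ has locally finite $H^{\alpha/2}$ energy in $\Omega$ and the balls of $\mathbb R^n$ involved are compactly contained in $\Omega$. See [MPS, Section 2], and [CRS, Lemma 7.2] for the third.

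- **(L1)** $\displaystyle\int_{\mathbf B_r^+}t^{1-\alpha}|\nabla F|^2\le C\iint_{B_{3r}\times\mathbb R^n}|\delta f|^2d\nu$.
- **(L2)** $\displaystyle\iint_{B_r\times B_r}|\delta f|^2d\nu\le C\int_{\mathbf B_{2r}^+}t^{1-\alpha}|\nabla F|^2$.
- **(L3)** Suppose that $G-F$ has finite weighted energy and compact support in $\mathbf B_R^+\cup B_R$, and let $g$ be the trace of $G$. Then, with $c_0=c_0(n,\alpha)>0$,
$$\int_{\mathbf B_R^+}t^{1-\alpha}\big(|\nabla G|^2-|\nabla F|^2\big)\ge c_0\iint\big(|\delta g|^2-|\delta f|^2\big)d\nu .$$

Summing over an orthonormal basis shows that all three hold for $\mathsf H$-valued maps, with the same constants.

Let $V$ be the extension of $\Psi\circ u$, and define
$$\mathbf m_u=t^{1-\alpha}\|\nabla V\|^2\,\mathbf 1_{\{t>0\}}\,dx\,dt,\qquad\Theta_u(x,r)=r^{-d}\,\mathbf m_u(\mathbf B_r(x)).$$
This is finite when $B_r(x)\Subset\Omega$, by (L1) and the bound $\|\nabla V\|\le C/t$. Moreover, (L1) and (L2) give
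$$\Theta_u(x,r)\le C\theta_u(x,3r),\qquad r^{-d}[u]^p_{B_r(x)}\le C\Theta_u(x,2r).\tag{4.1}$$

**Proposition 4.1.** Let $u$ be stationary, $B_R(x)\Subset\Omega$ and $0<r<R$. With $\rho$ denoting the distance to $(x,0)$,
$$\Theta_u(x,R)-\Theta_u(x,r)=2\int_{\mathbf B_R^+(x)\setminus\mathbf B_r^+(x)}t^{1-\alpha}\rho^{-d}\,\|\partial_\rho V\|^2 .\tag{4.2}$$
If $B_{2R}(x)\Subset\Omega$ and $r\le R/2$, then also
$$\theta_u(x,r)\le C\Theta_u(x,2R)+C(r/R)^\alpha\theta_u(x,R).\tag{4.3}$$

*Proof.* Take $x=0$. Let $Y(X)=\phi(|X|)X$, where $\phi\in C_c^\infty([0,R))$ is constant near $0$. For small $|\tau|$, the map $\mathrm{id}+\tau Y$ is a diffeomorphism of the closed half-space. Let $V_\tau$ and $u_\tau$ be the compositions of $V$ and $u$ with it. The trace of $V_\tau$ is $\Psi\circ u_\tau$. By (L3), the function
$$\tau\longmapsto\int_{\mathbf B_R^+}t^{1-\alpha}\|\nabla V_\tau\|^2-c_0E(u_\tau;B_R)$$
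has a minimum at $0$.

A change of variables shows that both terms are differentiable. The second has derivative zero at $0$ by stationarity, so the first does too. Computing that derivative gives
$$\int t^{1-\alpha}\|\nabla V\|^2\big((n-\alpha)\phi+\rho\phi'\big)=2\int t^{1-\alpha}\rho\,\phi'\,\|\partial_\rho V\|^2 .$$
Let $\phi$ approximate $\mathbf 1_{[0,r)}$. For almost every $r$ we get
$$\partial_r\Theta_u(0,r)=2r^{-d}\int_{\partial\mathbf B_r\cap\{t>0\}}t^{1-\alpha}\|\partial_\rho V\|^2.$$
Integration proves (4.2).

For (4.3) we may assume $R=2^lr$ with $l\geq1$. Put $M=\Theta_u(0,2R)$. By (4.1) and (4.2), $\rho^{-d}[u]^p_{B_\rho}\le CM$ for all $\rho\le R$. By (1.1) and telescoping, the mean of $|\delta u|^p$ on $B_r\times B_{2^jr}$ is at most $Cj^pM$ for $1\le j\le l$.

The contributions to $\theta_u(0,r)$ are therefore bounded as follows:

- $B_r\times B_{2r}$ contributes at most $CM$.
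- $B_r\times(B_{2^jr}\setminus B_{2^{j-1}r})$ contributes at most $C2^{-j\alpha}j^pM$, for $2\le j\le l$.
- $B_r\times B_R^c$ contributes at most $C2^{-l\alpha}(l^pM+\theta_u(0,R))$, by comparison with $(u)_{B_R}$ and (1.1).

Summing proves (4.3). ∎

This proves part 1 of Theorem C.

## 5. A fractional Luckhaus lemma

In this section $p\in(1,\infty)$ is arbitrary. We prove a nonlocal version of the gluing lemma of [Lu]. The averaging over translated grids is inspired by [BM], and the flattening of one coordinate by the opening technique of [BL].

Let $Q=\{|x|_\infty<\ell\}$ and $L_t=\{x:||x|_\infty-\ell|<t\}$. Let $h>0$ be such that $\ell/h\ge8$ is an integer.

**Lemma 5.1.** Given $Q$, $h$ and $M$, there is $\sigma>0$ with the following property. Suppose that $u,w:\mathbb R^n\to\mathcal N$ satisfy
$$(\mu_u+\mu_w)(L_{7h})\le M,\qquad\|u-w\|_{L^p(L_{7h})}\le\sigma.$$
Then there is $z:\mathbb R^n\to\mathcal N$, equal to $w$ on $Q\setminus L_{3h}$ and to $u$ off $Q\cup L_{3h}$, such that
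$$\mu_z(L_{3h})\le C(\mu_u+\mu_w)(L_{7h})+Ch^{-\alpha}\|u-w\|^p_{L^p(L_{7h})}.\tag{5.1}$$
The constant $C$ depends only on $n,s,p,\mathcal N$.

*Proof.* Scale so that $h=1$. Put $k=\lfloor\alpha\rfloor\le n-1$.

**Step 1: construction.** Write $x_j=m_j+t_j$, with $m_j\in\mathbb Z$ and $|t_j|\le1/2$. Let $\varrho(x)$ be the $(k+1)$-th smallest of the numbers $|t_j|$. The function $\varrho$ is periodic and $1$-Lipschitz. Since $\alpha<k+1$, the function $\varrho^{-\alpha}$ is locally integrable.

Off the null set $\{\varrho=0\}$ define
$$R(x)_j=m_j+\frac{t_j}{2\max\{|t_j|,\varrho(x)\}} .$$
At least $n-k$ coordinates of $R(x)$ lie in $\frac12+\mathbb Z$. For fixed $\varrho$, the right side is a $\frac1{2\varrho}$-Lipschitz function of $x_j\in\mathbb R$. Replacing $\varrho$ by $\varrho'$ changes it by at most $|\varrho-\varrho'|/(2\max\{\varrho,\varrho'\})$. Hence $|\delta R|\le C|x-y|/\varrho(x)$.

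Obtain $P(x)$ by applying to each coordinate of $R(x)$ the Lipschitz map
$$m+t\longmapsto m+\operatorname{sgn}(t)\,(2|t|-\tfrac12)_+\qquad(m\in\mathbb Z,\ |t|\le\tfrac12).$$
This map fixes half-integers and sends $[m-\frac14,m+\frac14]$ to $m$. Both $R$ and $P$ move each coordinate by at most $1/2$.

Let $\zeta$ be a cutoff equal to $1$ on $L_1$ and to $0$ off $L_2$. Let $\chi$ equal $1$ below $\ell-\frac14$, equal $0$ above $\ell+\frac14$, and be affine in between. Put
$$\Phi(x)=x+\zeta(x)(P(x)-x),\qquad\eta(x)=\chi(|R(x)|_\infty).$$
With $g=C/\varrho\geq1$ we have
$$|\Phi(x)-x|_\infty\le\tfrac12,\qquad|\delta\Phi|+|\delta\eta|\le g(x)|x-y|.\tag{5.2}$$

If $0<\eta(x)<1$, then $x\in L_1$ and some coordinate of $R(x)$ is within $1/4$ of $\pm\ell$. So $\Phi(x)=P(x)$ lies in
$$S=\{y\in\overline{L_2}:\text{at least }n-k+1\text{ coordinates of $y$ lie in }\tfrac12\mathbb Z\}.$$
This set is empty if $k=0$. Otherwise it lies in finitely many $(k-1)$-planes.

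Fix Borel representatives of $u$ and $w$. For $|a|_\infty<1$ define
$$z_a(x+a)=\eta(x)\,w(\Phi(x)+a)+(1-\eta(x))\,u(\Phi(x)+a).$$
Then $z_a=w$ on $Q\setminus L_3$, and $z_a=u$ off $Q\cup L_3$.

**Step 2: average energy.** Fix $x\in L_4$ and let $G_x=\{q:|q-x|_\infty<3\}\subset L_7$. We claim that
$$\int_{|a|_\infty<1}\int_{\mathbb R^n}\frac{|u(\Phi(x)+a)-u(\Phi(y)+a)|^p}{|x-y|^{n+\alpha}}\,dy\,da\le Cg(x)^\alpha\mu_u(G_x).\tag{5.3}$$

For $|x-y|>1$, compare both values with $(u)_{G_x}$. By (5.2) and (1.1), this part of the integral is at most
$$C\int_{\mathbb R^n}\frac{|u(q)-(u)_{G_x}|^p}{(1+|q-x|)^{n+\alpha}}\,dq\le C\mu_u(G_x).$$

For $|x-y|\le1$, both arguments of $u$ lie in $G_x$. They are at distance at most $\rho=g(x)|x-y|$ from each other. Compare both values with $u(\Phi(x)+a+\xi)$ and average over $|\xi|<\rho$. The $a$-integral of the numerator is then at most
$$C\rho^{-n}\int_{|\xi|<2\rho}W(\xi)\,d\xi,\qquad W(\xi)=\int_{G_x}|u(q+\xi)-u(q)|^pdq .$$
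Integration in $y$ gives at most $Cg(x)^\alpha\int W(\xi)|\xi|^{-n-\alpha}d\xi=Cg(x)^\alpha\mu_u(G_x)$. This proves (5.3). The same estimate holds for $w$.

The remaining term in $z_a(x+a)-z_a(y+a)$ is $\delta\eta\cdot(w-u)(\Phi(x)+a)$. By (5.2) and $|\delta\eta|\le1$, we have $D_\eta(x)\le Cg(x)^\alpha$. Integrate over $x\in L_4$, and use $\int_{G_q}g^\alpha\le C$ for all $q$. This yields
$$\int_{|a|_\infty<1}\mu_{z_a}(L_3)\,da\le C(\mu_u+\mu_w)(L_7)+C\|u-w\|^p_{L^p(L_7)}.\tag{5.4}$$

**Step 3: distance to $\mathcal N$.** If $k=0$, then $z_a$ is already $\mathcal N$-valued, and (5.4) finishes the proof. Suppose $k\ge1$.

Let $f$ be $u-w$ times a cutoff equal to $1$ on $L_4$ and to $0$ off $L_5$. Then $\|f\|_p\le\sigma$ and, for $\sigma\le1$, $[f]^p_{\mathbb R^n}\le C(M+1)$. Put $f_j(x)=(f)_{B_{2^{-j}}(x)}$.

Cover $S$ by $C_\ell2^{j(k-1)}$ balls $B$ of radius $2^{-j}$. On any ball of this radius,
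$$\sup_B|f_j|^p\le C(|f|^p)_{2B},\qquad\sup_B|f_{j+1}-f_j|^p\le C2^{j(n-\alpha)}\mu_f(2B).$$
Translate the covering by $a$ and integrate in $a$. We get
$$\int\sup_{S+a}|f_j|^pda\le C_\ell2^{j(k-1)}\sigma^p,\qquad\int\sup_{S+a}|f_{j+1}-f_j|^pda\le C_\ell2^{j(k-1-\alpha)}(M+1).$$
Since $k-1<\alpha$, the function
$$F(a)=\sup_{S+a}|f_{j_0}|+\sum_{j\ge j_0}\sup_{S+a}|f_{j+1}-f_j|$$
has arbitrarily small $L^p$ norm if we take $j_0$ large and then $\sigma$ small.

By Fubini's theorem, for almost every $a$, the point $\Phi(x)+a$ is a Lebesgue point of $f$ for almost every $x$. For such $a$ we have $\operatorname{dist}(z_a,\mathcal N)\le F(a)$ almost everywhere.

By Chebyshev's inequality and (5.4), some $z_a$ satisfies (5.1) and takes values in a fixed tubular neighbourhood on which $\pi$ is Lipschitz. Set $z=\pi\circ z_a$. ∎

If $u$ is minimizing in a neighbourhood of $\overline{Q\cup L_{7h}}$, comparison with $z$ gives
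$$E(u;Q)\le[w]_Q^p+2\iint_{(Q\setminus L_{3h})\times(Q\cup L_{3h})^c}|w(x)-u(y)|^pd\nu+2\mu_z(L_{3h}).\tag{5.5}$$

**Corollary 5.2.** Let $u_i$ be minimizing in $B_{R_i}$, with $R_i\to\infty$ and $\limsup_i\mu_{u_i}(B_R)<\infty$ for every $R$. Then a subsequence converges almost everywhere to a map $u$ that is minimizing in $\mathbb R^n$. Moreover, $|\delta u_i|^p\to|\delta u|^p$ in $L^1(B_R\times\mathbb R^n;\nu)$ for every $R$.

*Proof.* By compact embedding we may assume that $u_i\to u$ almost everywhere and that $\mu_{u_i}\rightharpoonup\mu$. Let $w$ be a competitor for $u$ with locally finite energy. Choose a large cube $Q$ containing the support of $w-u$, with $\mu(\partial Q)=0$.

For small fixed $h$ and large $i$, Lemma 5.1 applies to $u_i$ and $w$. By (5.1), (5.5) and dominated convergence,
$$\limsup_iE(u_i;Q)\le E(w;Q)+C(\mu+\mu_w)(\overline{L_{7h}}).$$
Let $h\to0$. Fatou's lemma then shows that $u$ is minimizing. The choice $w=u$ gives $E(u_i;Q)\to E(u;Q)$, and Scheffé's lemma gives the $L^1$ convergence. ∎

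## 6. Proofs of Theorems B and C

### 6.1. Small energy regularity

**Proposition 6.1.** Assume one of the following:

- (a) $u$ is minimizing;
- (b) $u$ is stationary, $p\le2$ and $\alpha\ne1$.

There is $\varepsilon_*=\varepsilon_*(n,s,p,\mathcal N)>0$ such that, if $B_R(x_0)\Subset\Omega$ and $\theta_u(x_0,R)<\varepsilon_*$, then $u$ is Hölder continuous in $B_{R/4}(x_0)$.

*Proof.* Take $\gamma$ from Theorem A with $\Lambda=1$, and put $\beta=\frac p2\min\{\gamma,s\}$. We claim that there are $m\in\mathbb N$ and $\varepsilon_0>0$ such that, whenever $B_{2^{m+1}}\subset\Omega$ and $0<\varepsilon\le\varepsilon_0$,
$$\theta_u(0,2^j)\le2^{j\beta}\varepsilon^p\ \text{ for }0\le j\le m\quad\Longrightarrow\quad\theta_u(0,\tfrac12)\le2^{-\beta}\varepsilon^p.\tag{6.1}$$

Granting this, take $\varepsilon_*=2^{-(m+2)d}\varepsilon_0^p$ and $r_0=2^{-m-2}R$. Scaling and induction give $\theta_u(x,2^{-l}r_0)\le2^{-l\beta}\varepsilon_0^p$ for all $x\in B_{R/2}(x_0)$ and $l\ge0$. The proposition then follows from (1.1) and Campanato's theorem.

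Suppose that (6.1) fails for maps $u_i$, with $m=i$ and $\varepsilon_i\to0$. Let $b_i\in\mathcal N$ be a point nearest to $(u_i)_{B_1}$, and put $v_i=(u_i-b_i)/\varepsilon_i$. We will show that $\mu_{v_i}(B_{1/2})\to0$, which is a contradiction.

**The limit vanishes.** The choice of $b_i$ gives
$$|(v_i)_{B_1}|\le\big(|v_i-(v_i)_{B_1}|\big)_{B_1}.\tag{6.2}$$
By (1.1) and telescoping,
$$(|v_i|^p)_{B_R}+R^\alpha\int_{B_R^c}\frac{|v_i|^p}{|y|^{n+\alpha}}\,dy\le CR^\beta\qquad(1\le R\le2^i).\tag{6.3}$$
The sequence is bounded in $W^{s,p}_{\rm loc}$, and $\beta<\alpha$. So a subsequence converges to some $v$, almost everywhere and in $L^p((1+|y|)^{-n-\alpha}dy)$. The limit satisfies (6.3) for all $R\ge1$.

The maps $J(\delta v_i)$ are bounded in $L^{p/(p-1)}(B_R\times\mathbb R^n;\nu)$ and converge almost everywhere. Hence they converge weakly to $J(\delta v)$. By (1.3),
$$|\langle v_i,\varphi\rangle|\le C\varepsilon_i\int|\varphi|\,d\mu_{v_i}.\tag{6.4}$$
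Thus $\langle v,\varphi\rangle=0$ for all $\varphi\in C_c^\infty(\mathbb R^n;\mathbb R^N)$.

Theorem A and (6.3) give $[v]_{C^{0,\gamma}(B_{R/4})}\le CR^{\beta/p-\gamma}$, which tends to $0$ as $R\to\infty$. So $v$ is constant, and (6.2) forces $v=0$.

**Case (a).** We may assume $\mu_{v_i}\rightharpoonup\mu$. Choose $\ell\in(1,2)$ with $\mu(\partial Q)=0$. For fixed $h$ and large $i$, apply Lemma 5.1 to $u_i$ and the constant map $b_i$. Divide (5.1) and (5.5) by $\varepsilon_i^p$. Since $v_i\to0$ in the weighted $L^p$ space,
$$\limsup_i\mu_{v_i}(Q)\le C\mu(\overline{L_{7h}}).$$
The right side tends to $0$ as $h\to0$.

**Case (b).** Here $d\notin\mathbb N$. By (4.1) and (4.3),
$$\Theta_{u_i}(x,r)+\theta_{u_i}(x,r)\le C\varepsilon_i^p\qquad(x\in B_2,\ r\le1).$$
In view of (1.1), (4.1) and (4.2), Corollary 3.2 applies to $\mathbf m_{u_i}$ restricted to $\mathbf B_3$, with $\mu=\mu_{u_i}$ and $M=C\varepsilon_i^p$. Together with (6.3), it gives
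$$\int_{B_1}|v_i|\,d\mu_{v_i}\le C .$$

Let $\eta$ be a cutoff between $B_{1/2}$ and $B_1$. By (6.4), $\langle v_i,\eta v_i\rangle\to0$. Since $\delta(\eta v_i)=\eta(x)\delta v_i+v_i(y)\delta\eta$, Hölder's inequality gives
$$\mu_{v_i}(B_{1/2})\le\langle v_i,\eta v_i\rangle+\big(2\mu_{v_i}(B_1)\big)^{1-1/p}\Big(\int|v_i|^pD_\eta\Big)^{1/p}.$$
The last integral tends to $0$, because $D_\eta(y)\le C(1+|y|)^{-n-\alpha}$. ∎

### 6.2. The singular set

In cases (a) and (b), define
$$\Sigma(u)=\{x\in\Omega:\theta_u(x,r)\ge\varepsilon_*\text{ whenever }B_r(x)\Subset\Omega\}.$$
This set is relatively closed, and $u$ is locally Hölder continuous off it. Since $D_u\in L^1_{\rm loc}(\Omega)$, the standard density theorem for integrable functions gives $\mathcal H^d(\Sigma(u))=0$. This proves the first assertion of Theorem B.

**Theorem C when $\alpha\ne1$.** Let $r\to0$ in (4.3). We find that $\Theta_u(x,R)\ge\varepsilon_*/C$ for all $x\in\Sigma(u)$ and $B_R(x)\Subset\Omega$. As in the proof of Theorem E, Proposition 3.1 gives
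$$\dim_{\mathcal H}\Sigma(u)\le\lfloor d\rfloor=n-\lfloor\alpha\rfloor-1 .$$

The two remaining assertions concern minimizers and follow from Federer's blow-up argument [Fe]. Under the convergence in Corollary 5.2, limits of points of $\Sigma(u_i)$ belong to $\Sigma(u)$. If $\limsup_{r\to0}\theta_u(x,r)<\infty$, that corollary applies to $u(x+r_i\,\cdot)$ for any $r_i\to0$. We call the limits *tangent maps* at $x$.

Let $\mathcal H^t_\infty(A)$ be the infimum of $\sum(\operatorname{diam}A_j)^t$ over countable covers of $A$. For $\mathcal H^t$-almost every $x\in\Sigma(u)$, the density theorem for this content gives
$$\limsup_{r\to0}r^{-t}\mathcal H^t_\infty\big(\Sigma(u)\cap\overline{B_r(x)}\big)\ge1.$$
If $\limsup_{r\to0}\theta_u(x,r)<\infty$ at such a point, some tangent map $\tilde u$ therefore satisfies
$$\mathcal H^t_\infty\big(\Sigma(\tilde u)\cap\overline{B_1}\big)\ge\tfrac12 .\tag{6.5}$$

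**The second assertion of Theorem B.** Suppose it fails. Then there are $t_i\uparrow d$ and minimizers $\tilde u_i$ in $\mathbb R^n$ satisfying (6.5) with $t=t_i$, and with $\theta_{\tilde u_i}(0,R)\le\Lambda$ for all $R$. A subsequence converges to a minimizer $\tilde u$.

Since $\mathcal H^d(\Sigma(\tilde u))=0$, we can cover $\Sigma(\tilde u)\cap\overline{B_1}$ by finitely many open balls with $\sum(\operatorname{diam})^d<1/2$. For large $i$ these balls also cover $\Sigma(\tilde u_i)\cap\overline{B_1}$. This contradicts (6.5).

**Theorem C for minimizers when $\alpha=1$.** By (4.3), tangent maps exist at every point.

Under the convergence in Corollary 5.2, the maps $\delta(\Psi\circ u_i)$ converge almost everywhere, and their norms in $L^2(B_R\times\mathbb R^n,\nu;\mathsf H)$ converge. So they converge strongly. Applying (L1) to $\Psi\circ u_i-\Psi\circ u$ shows that $\Theta_{u_i}(0,R)\to\Theta_u(0,R)$.

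It follows that $\Theta_{\tilde u}(0,\cdot)$ is constant for every tangent map $\tilde u$. By (4.2) and the injectivity of $\Psi$, tangent maps are $0$-homogeneous.

Suppose that $\mathcal H^t(\Sigma(u))>0$ for some $t>n-2$. By (6.5), there is a homogeneous minimizer $\tilde u$ with $\mathcal H^t(\Sigma(\tilde u))>0$. Suppose $\tilde u$ is invariant under translations in a subspace $W$ with $\dim W\le n-2$. Then we can obtain (6.5) for a tangent map of $\tilde u$ at some point $x\notin W$. By the homogeneity of $\tilde u$, this tangent map is invariant along $W\oplus\mathbb Rx$.

Starting from $W=\{0\}$ and repeating, we reach a nonconstant homogeneous minimizer that depends on one variable, say $x_1$. It takes two different constant values on the two half-spaces. Its energy density is then $c|x_1|^{-1}$ with $c>0$, which is not locally integrable. This contradiction proves $\dim_{\mathcal H}\Sigma(u)\le n-2$, and completes the proofs of Theorems B and C. ∎

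## 7. Proof of Theorem D

Let $p>2$ and $\alpha<1$. First take $n=1$, and consider the absolutely convergent integral
$$(T_1,T_2)=\int_{\mathbb R}\frac{J(u(1)-u(y))}{|1-y|^{1+\alpha}}\,dy\in\mathbb C\times\mathbb R .$$
For $y=e^t$ we have $u(1)-u(y)=(1-e^{i\omega t},0)$. For $y=-e^t$ we have $u(1)-u(y)=(1+e^{i\omega t},2)$. Hence $\operatorname{Re}T_1>0$ and $T_2>0$.

The same substitutions give $\operatorname{Im}T_1=2^{p-1}(G_--G_+)$, where
$$G_-=\int_0^\infty\sin(\omega t)\big(1+\cos^2\tfrac{\omega t}2\big)^{\frac{p-2}2}k_-(t)\,dt,\qquad G_+=\int_0^\infty\sin(\omega t)\,\big|\sin\tfrac{\omega t}2\big|^{p-2}k_+(t)\,dt,$$
$$k_-(t)=\frac{\sinh\frac{(1-\alpha)t}2}{(2\cosh\frac t2)^{1+\alpha}},\qquad k_+(t)=\frac{\sinh\frac{(1-\alpha)t}2}{(2\sinh\frac t2)^{1+\alpha}} .$$
Both kernels and their derivatives decay exponentially at infinity.

**Choice of $\omega$.** As $\omega\to0$, dominated convergence gives
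$$G_-/\omega\to2^{(p-2)/2}\int_0^\infty tk_-\,dt>0,\qquad G_+/\omega\to0 .$$
The second limit uses $p>2$.

Integration by parts gives
$$\omega G_-=\frac4p\int_0^\infty\big(1+\cos^2\tfrac{\omega t}2\big)^{p/2}k_-'\,dt,\qquad\omega G_+=\frac4p\int_0^\infty\big|\sin\tfrac{\omega t}2\big|^p(-k_+')\,dt .$$
As $\omega\to\infty$, the first expression stays bounded. The second tends to $+\infty$, because $-k_+'(t)\sim\frac{\alpha(1-\alpha)}2t^{-1-\alpha}$ as $t\to0$.

By continuity, $\operatorname{Im}T_1=0$ for some $\omega>0$. Fix this $\omega$ and put
$$\mathcal N=\{(z,h)\in\mathbb C\times\mathbb R:\ T_1|z|^2+T_2h^2=T_1+T_2\}.$$

**Outer variations.** Now let $n$ be arbitrary. The map $u$ takes values in $\mathcal N$. Both $D_u(x)$ and $\int|\delta u|^{p-1}|x-y|^{-n-\alpha}dy$ are constant multiples of $|x_1|^{-\alpha}$, which is locally integrable. Integrating out $y_2,\dots,y_n$ and scaling gives
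$$\int_{\mathbb R^n}\frac{J(\delta u)}{|x-y|^{n+\alpha}}\,dy=c\,|x_1|^{-\alpha}\operatorname{sgn}(x_1)\,\big(T_1|x_1|^{i\omega},T_2\big).$$
This vector is normal to $\mathcal N$ at $u(x)$. Hence $u$ is critical for outer variations.

**Inner variations.** Up to sign, the first variation along a field $X$ is
$$I(X)=\iint|\delta u|^p\Big(\operatorname{div}X(x)+\operatorname{div}X(y)-(n+\alpha)\frac{\delta X\cdot(x-y)}{|x-y|^2}\Big)d\nu .$$
It vanishes if $X_1\equiv0$, since the variation then leaves $u$ unchanged. It also vanishes if $X$ is supported away from $\{x_1=0\}$. Indeed, $u$ is smooth there and $(X\cdot\nabla)u$ is tangent to $\mathcal N$.

If $X_1=0$ on $\{x_1=0\}$, cutting $X_1$ off near that hyperplane produces uniformly Lipschitz approximations of $X$. Dominated convergence then gives $I(X)=0$.

Finally, let $\sigma$ be the reflection in $\{x_1=0\}$. The function $|\delta u|$ is invariant under $(x,y)\mapsto(\sigma x,\sigma y)$. So for every $X$,
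$$I(X)=I\big(\tfrac12(X+\sigma\circ X\circ\sigma)\big).$$
The first component of the last field vanishes on $\{x_1=0\}$, so $I(X)=0$. Thus $u$ is stationary. ∎
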